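# Computing Nash Equilibria: Approximation and Average-Case Complexity

Claude

*Autonomous unpublished manuscript*

**Abstract**

We reduce a subset-sum problem from code-based cryptography to the computation of an $\epsilon$-approximate Nash equilibrium, for an absolute constant $\epsilon>0$. Given any $3n$ vectors in $\mathbb F_3^n$, a randomized reduction builds a bimatrix game with $N=2^{\tilde O(\sqrt n)}$ strategies in which every $\epsilon$-approximate equilibrium reveals a nonempty subset of the vectors with sum zero. The fastest known algorithms for finding such a subset take exponential time. Hence bimatrix games have no polynomial-time approximation scheme unless this time can be cut to $2^{\tilde O(\sqrt n)}$. If exponential time is necessary, then the $N^{O(\log N)}$ algorithm of Lipton, Markakis and Mehta is optimal up to a factor $O((\log\log N)^3)$ in the exponent. If random instances are hard, the same bounds hold on an efficiently samplable distribution of games. Earlier lower bounds for constant $\epsilon$ assumed that **PPAD** itself requires nearly exponential time. Our main tool is a reduction from path-following to games that uses no PCP and charges one unit for a dense linear form.

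# 1 Introduction

In a *bimatrix game* $(\mathbf A,\mathbf B)$, with $\mathbf A,\mathbf B\in[0,1]^{N\times N}$, two players choose probability vectors $\mathbf x$ and $\mathbf y$ and receive $\mathbf x^T\mathbf A\mathbf y$ and $\mathbf x^T\mathbf B\mathbf y$. The pair is an *$\epsilon$-approximate Nash equilibrium* if neither player gains more than $\epsilon$ by deviating alone. Lipton, Markakis and Mehta [23] find one in time $N^{O(\log N/\epsilon^2)}$.

Chen, Deng and Teng [12] proved that the problem is **PPAD**-complete for $\epsilon=1/N^{\Theta(1)}$. They ended with two conjectures about constant parameters.

1. **Approximation**: for each fixed $\epsilon$, an $\epsilon$-approximate equilibrium can be found in polynomial time. That is, there is a PTAS.
2. **Smoothed complexity**: under random perturbations of fixed magnitude, an equilibrium can be found in expected polynomial time.

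Boodaghians, Brakensiek, Hopkins and Rubinstein [10] refuted the second conjecture unless **PPAD** has randomized polynomial-time algorithms. The evidence against the first rests on a much stronger premise. Following Babichenko, Papadimitriou and Rubinstein [6], Rubinstein [28] proved a quasi-polynomial lower bound under the *exponential time hypothesis for* **PPAD**, which says that END-OF-LINE instances of length $L$ require time $2^{\tilde\Omega(L)}$. The PCP theorem for **PPAD** [25] and Golowich's bounds for vanishing $\epsilon$ [17] sharpen this conclusion but keep the hypothesis.

One would like evidence from a problem studied independently of equilibria. Cryptography supplies such evidence for exact equilibria [9]. It does not carry over to constant $\epsilon$, because the reductions above turn an instance of length $L$ into a game with about $2^{\sqrt L}$ strategies. A quadratic loss on the way to END-OF-LINE therefore erases even exponential hardness.

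In this paper we start from the following problem:

> Given $3n$ vectors in $\mathbb F_3^n$, find a nonempty subset of them with sum zero.

By Olson's theorem [24], a solution exists as soon as there are more than $2n$ vectors. The problem is a basic case of the short integer solution problem in the $\ell_\infty$ norm. It is also a form of ternary syndrome decoding at large weight [11], which, with other parameters, underlies the Wave signature scheme [15]. It has been attacked both classically and quantumly [14, 21, 22]. A polynomial-time algorithm is known for about $n^2/3$ vectors [22]. For $3n$ vectors we know of no $2^{o(n)}$-time algorithm, even on random inputs.

We reduce the problem, in the worst case, to finding an $\epsilon$-approximate equilibrium of a game with $2^{O(\sqrt n\log^{3/2}n)}$ strategies, where $\epsilon$ is an absolute constant (Theorem 3). A PTAS would thus solve it in time $2^{\tilde O(\sqrt n)}$. To our knowledge, the literature has not previously excluded a PTAS under an assumption about a problem from outside the theory of **PPAD**. The result is conditional, and we do not know whether our assumption implies, or follows from, the exponential time hypothesis for **PPAD**.

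The obstacle is that the input has $\Theta(n^2)$ entries. An ordinary END-OF-LINE circuit containing them already suffers the fatal quadratic loss. We get around this in two steps. First, we build a path-following instance that uses only $O(n\log n)$ operations, where one operation may evaluate an arbitrary linear form. Second, we show that a game can check such operations directly. A player accuses the current vertex of breaking a linear condition and backs the accusation with a certificate of length $\tilde O(\sqrt n)$. Best responses search over all accusations, so no PCP is needed.

Several ingredients are borrowed.

- Section 3 turns two classical existence proofs into sign-reversing involutions. One is the character-covering argument of van Emde Boas and Kruyswijk (see [3]). The other is the Chevalley–Warning argument [4], whose algorithmic form appears in [26, 19]. We join them by the involution principle [16], in the spirit of the Nullstellensatz characterization of **PPAD** [18].
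- Section 4 uses the Merlin–Arthur protocol of Aaronson and Wigderson [1], which Abboud, Rubinstein and Williams [2] brought to hardness of approximation. It also uses the bivariate test of Polishchuk and Spielman [27] and Althöfer's uniformity gadget [5]. Our two-dimensional clock plays the role of the path embedding of Hirsch, Papadimitriou and Vavasis [20].

A 2026 manuscript titled *PPAD hardness from SIS* is cited in [7]. We have not seen it. It may overlap with the polynomial-time content of Section 3, for which we claim no priority.

## 1.1 Notations

We write $[k]=\{1,\dots,k\}$, and $\mathbb 1[\cdot]$ for the indicator of a statement. Residues modulo $d$ are identified with $0,\dots,d-1$. The number of ones in a binary vector $\mathbf e$ is $|\mathbf e|$. Throughout, $\mathbb F=\mathbb F_q$ is a prime field. A *flat* is the solution set of a given system of linear equations over $\mathbb F$.

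## 1.2 Organization of the Paper

Section 2 defines three search problems. Section 3 reduces subset sum to path-following. Section 4 reduces path-following to approximate Nash equilibria. Section 5 draws the worst-case and average-case consequences, and Section 6 gives remarks and open questions.

# 2 PPAD and Subset Sums

## 2.1 Problem SUBSET-SUM$^d$

Fix a prime power $d=p^r\ge3$.

**Definition 1 (SUBSET-SUM$^d$).** *The input is a matrix $\mathbf H\in\mathbb Z_d^{n\times m}$ with columns $\mathbf h_1,\dots,\mathbf h_m$. A solution is a nonzero $\mathbf e\in\{0,1\}^m$ with $\mathbf H\mathbf e=\mathbf 0$.*

We always take $m=\lceil Cn\rceil$, for a fixed constant
$$C>c_d:=\frac{\ln d}{\ln\big(d/(d-1)\big)}.$$
Since $c_3<2.71$ and $c_4<4.82$, this allows $m=3n$ for $d=3$ and $m=5n$ for $d=4$. Also $c_d>d-1$, because $(d/(d-1))^{d-1}<3\le d$. Hidden constants in statements about SUBSET-SUM$^d$ may depend on $d$ and $C$.

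## 2.2 Problem LINE

**Definition 2 (Programs).** *A program over $\mathbb F$ has input registers followed by instructions. Each instruction fills a new register $z_t$ from earlier ones in one of two ways:*

- *table: $z_t:=g(z_a,z_b)$, for an arbitrary given function $g:\mathbb F^2\to\mathbb F$;*
- *sum: $z_t:=\ell_{z_a}(z_1,\dots,z_{t-1})$, for an arbitrary given list $(\ell_\alpha)_{\alpha\in\mathbb F}$ of linear forms.*

*Some registers are designated as outputs. The size of the program is its number of registers.*

A program of size $s$ has a description of length polynomial in $q$ and $s$.

**Definition 3 (LINE).** *An instance of size $s$ consists of programs $S,P:\mathbb F^\kappa\to\mathbb F^\kappa$ of size at most $s$, where $q>300s$, and a vertex $\mathbf u_0\in\mathbb F^\kappa$. There is an edge $\mathbf u\to\mathbf v$ when $S(\mathbf u)=\mathbf v$ and $P(\mathbf v)=\mathbf u$. Loops are allowed, and $\mathbf u_0$ has no incoming edge. The output is an end: a vertex with no outgoing edge, or a vertex other than $\mathbf u_0$ with no incoming edge.*

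With Boolean circuits in place of programs, this is END-OF-LINE, the problem that defines **PPAD** [26].

## 2.3 Problem FLAT-LINE

The game will work with a more local form of LINE.

**Definition 4 (FLAT-LINE).** *An instance of width $k$, where $q>100k$, consists of a set $V\subseteq\mathbb F^{k\times k}$ and maps $\mathrm{succ},\mathrm{pred}$ from $\mathbb F^{k\times k}$ to itself.*

- *The complement of $V$ is given as a union of flats.*
- *Each map is given by a partition of $\mathbb F^{k\times k}$ into flats $\Phi$, called cells, and vectors $\Delta_\Phi$. It sends $\mathbf z\in\Phi$ to $\mathbf z+\Delta_\Phi$.*

*There are $q^{O(1)}$ flats, each with at most four equations. There is an edge $\mathbf z\to\mathbf z'$ when $\mathbf z,\mathbf z'\in V$, $\mathrm{succ}(\mathbf z)=\mathbf z'$ and $\mathrm{pred}(\mathbf z')=\mathbf z$. The vector $\mathbf 0$ lies in $V$ and has no incoming edge. The output is an end: an element of $V$ with no outgoing edge, or of $V\setminus\{\mathbf 0\}$ with no incoming edge.*

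**Lemma 1 (Localization).** *LINE of size $s$ reduces in time $q^{O(1)}$ to FLAT-LINE of width at most $3\sqrt s$ over the same field.*

The proof is in Appendix A.

# 3 From SUBSET-SUM$^d$ to LINE

The idea is to derive $1=0$ from the absence of a solution. One argument shows that $1$ is a multiple of $d^n$. A second shows that $d^n=0$. Both proceed by explicit cancellations, and following these cancellations traces a path.

## 3.1 Signed Sets

Call a program *small* if its size is $O(n\log n)$. All integers in this section are at most $n^{O(1)}$. We choose the prime $q=n^{O(1)}$ large enough that the constant-length tuples of such integers used below fit in one register. A program can test that its inputs are in range. After that, each of the following costs $O(1)$ instructions:

- any function of a constant number of these integers;
- reading a register whose address is stored in another register;
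- a prefix sum $\sum_{i'<i}g_{i'}e_{i'}$, with fixed coefficients $g_{i'}$ and a stored index $i$.

In particular, multiplying a vector by a fixed $O(n)\times O(n)$ matrix modulo $d$ costs $O(n)$ instructions.

**Definition 5 (Signed Sets and Links).** *A signed set is a set of tuples of $O(n)$ integers, each tuple having a sign $\pm1$, such that membership and sign are computed by a small program. We write $X+X'$ for disjoint union, $-X$ for reversal of all signs, and $X\times X'$ for the product, in which signs multiply. The set $\mathbf 1$ has a single positive element, the empty tuple. Ordinary sets are taken to be positive.*

*A link $X\simeq X'$ is an involution of $X+(-X')$, computed by a small program, in which each element either is sent to an element of opposite sign, or is fixed and has a solution $\mathbf e$ as one of its components.*

A link $X\simeq X'$ gives links $Z\times X\simeq Z\times X'$ and $X+Z\simeq X'+Z$. In the second, the two copies of $Z$ are matched with each other.

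**Lemma 2 (Chains).** *A chain $\mathbf 1=X_0\simeq X_1\simeq\dots\simeq X_b=\emptyset$ of constant length gives a LINE instance of size $O(n\log n)$ in which every end contains a solution.*

*Proof.* Encode the elements of $X_0,\dots,X_{b-1}$, tagged by their set, as vectors of a common length. Give every other vector a loop. Let $\mathbf u_0$ be the element of $X_0$.

An element other than $\mathbf u_0$ takes part in two links. It is positive in one and negative in the other. Let $S$ apply the involution of the first, and $P$ that of the second. The element $\mathbf u_0$ is positive in its only link, which defines $S(\mathbf u_0)$. Put $P(\mathbf u_0)=\mathbf u_0$. As $\mathbf u_0$ contains no solution, $S(\mathbf u_0)\ne\mathbf u_0$, so $\mathbf u_0$ has no incoming edge.

Every matched pair is an edge from its positive element to its negative element. Therefore every end is a fixed point of some link. □

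## 3.2 Two Cancellations

Let $w=\lfloor(m-1)/(d-1)\rfloor$ and $j=\lceil\beta n\rceil$, for a small constant $\beta>0$. Choose $\mathbf c\in\mathbb Z_d^m$ and $\mathbf R\in\mathbb Z_d^{w\times n}$ uniformly at random.

**Lemma 3 (Good Choices).** *For every $\mathbf H$, the following hold with probability $1-2^{-\Omega(n)}$.*

**A.** *For every $\chi\in\mathbb Z_d^n$ there is an $i\in[m]$ with $\chi\cdot\mathbf h_i+c_i=0$.*

**B.** *For every nonzero $\mathbf v\in\mathbb Z_d^n$, the vector $\mathbf R\mathbf v$ has at least $j$ nonzero entries.*

*Proof.* Property **A** fails with probability at most $d^n(1-1/d)^m$. This is $2^{-\Omega(n)}$ because $C>c_d$.

Every nonzero $\mathbf v$ has a multiple $\mathbf v'$ of order $p$, and the support of $\mathbf R\mathbf v'$ lies in that of $\mathbf R\mathbf v$. There are fewer than $p^n$ vectors of order $p$. For each of them, the entries of $\mathbf R\mathbf v'$ are independent and uniform in the subgroup of order $p$. So **B** fails with probability at most $p^n\binom wjp^{-(w-j)}$. Since $C>d-1$, we have $w\ge(1+\Omega(1))n$. The bound is thus $2^{-\Omega(n)}$ for small enough $\beta$. □

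We assume **A** and **B** in the next two lemmas.

**Lemma 4 (Divisibility).** *There are signed sets $W$ and $U=Y\times\mathbb Z_p^{\,j}$ with $\mathbf 1\simeq W+U\simeq U$.*

*Proof.* Let $g_{l,i}\in\{0,\dots,d-1\}$ be the entries of $\mathbf R\mathbf H$. For $\mathbf e\in\{0,1\}^m$ and $l\in[w]$, define the integer $y_l=\sum_ig_{l,i}e_i$ and the lexicographically ordered set of *tokens*
$$\Theta_l(\mathbf e)=\{(0,0)\}\cup\{(i,a): e_i=1,\ 1\le a\le g_{l,i}\}.$$
It has $y_l+1$ elements. The number of nondecreasing $(d-1)$-tuples of its elements is
$$N_l=\binom{y_l+d-1}{d-1}.$$
If $d\nmid y_l$, then adding $y_l$ to $d-1$ in base $p$ produces a carry. In that case $p\mid N_l$, by Kummer's theorem.

Let $W$ consist of all $(\mathbf e,\tau_1,\dots,\tau_w)$, where $\tau_l$ is a nondecreasing $(d-1)$-tuple from $\Theta_l(\mathbf e)$. Its sign is $(-1)^{|\mathbf e|}$.

*The link $W+U\simeq U$.* It suffices to give a link $W\simeq\emptyset$. The tuples mention at most $w(d-1)<m$ indices $i\in[m]$, counted with multiplicity. We find an unmentioned index by bisection, always keeping the first half-interval that has fewer mentions than elements. This costs $O(n\log n)$ instructions and depends only on the $\tau_l$. Flipping $e_i$ at that index is a sign-reversing involution of $W$.

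*The link $\mathbf 1\simeq W+U$.* If $\mathbf H\mathbf e\ne\mathbf 0$, then by **B** at least $j$ rows $l$ have $d\nmid y_l$. Call the first $j$ of them *marked*. Let $Y$ consist of all $(\mathbf e,\rho_1,\dots,\rho_w)$ with $\mathbf H\mathbf e\ne\mathbf 0$, where $0\le\rho_l<N_l/p$ for marked $l$ and $0\le\rho_l<N_l$ for the other $l$. Its sign is $-(-1)^{|\mathbf e|}$. There are three cases for an element of $W$.

- If $\mathbf e=\mathbf 0$, then every $N_l$ equals $1$. So there is one such element, and it is positive. Match it with the element of $\mathbf 1$.
- If $\mathbf e$ is a solution, leave the element fixed.
- If $\mathbf H\mathbf e\ne\mathbf 0$, replace each $\tau_l$ by its lexicographic rank in $\{0,\dots,N_l-1\}$. For marked $l$, divide the rank by $p$, keep the quotient, and record the remainder. This is a sign-reversing bijection onto $U$.

It remains to check that this bijection and its inverse have small programs. The rank of the token $(i,a)$ is $a+\sum_{i'<i}g_{l,i'}e_{i'}$, a prefix sum. A token is recovered from its rank by binary search in $O(\log n)$ instructions. Given $y_l$, converting between $d-1$ token ranks and the rank of $\tau_l$ costs $O(1)$. Finally, compute for each $l$ the number of marked rows up to $l$. A marked row uses this count as the address of its remainder, and the row belonging to a given remainder is found by binary search. The total is $O(n\log n)$. □

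**Lemma 5 (Covering).** *There is a signed set $Q$ with $\mathbb Z_d^n\simeq Q\simeq\emptyset$.*

*Proof.* For $\mathbf e\in\{0,1\}^m$ and $\chi\in\mathbb Z_d^n$, let
$$\psi(\mathbf e,\chi)=\chi\cdot\mathbf H\mathbf e+\mathbf c\cdot\mathbf e=\sum_ie_i(\chi\cdot\mathbf h_i+c_i)\in\mathbb Z_d .$$
Let $Q$ consist of the pairs with $\psi\in\{0,d/p\}$. The sign is $(-1)^{|\mathbf e|}$ when $\psi=0$, and the opposite when $\psi=d/p$.

For $Q\simeq\emptyset$, flip $e_i$ at the first $i$ with $\chi\cdot\mathbf h_i+c_i=0$, which exists by **A**. This preserves $\psi$ and reverses the sign.

For $\mathbb Z_d^n\simeq Q$, note that the pairs with $\mathbf e=\mathbf 0$ form a positive copy of $\mathbb Z_d^n$. Match them with $\mathbb Z_d^n$, and fix the pairs in which $\mathbf e$ is a solution. If $\mathbf v=\mathbf H\mathbf e\neq\mathbf 0$, let $v_l$ be its first nonzero entry. Every nonzero subgroup of $\mathbb Z_d$ contains $d/p$, so there is a least $\lambda$ with $\lambda v_l=d/p$. Add $\lambda$ to $\chi_l$ if $\psi=0$, and subtract it if $\psi=d/p$. This exchanges the two values of $\psi$ and reverses the sign.

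Both involutions cost $O(n)$ instructions. □

## 3.3 The Reduction

**Theorem 1 (Subset Sums on a Line).** *In randomized polynomial time, an instance of SUBSET-SUM$^d$ can be mapped to a LINE instance of size $O(n\log n)$ with $q=n^{O(1)}$. With probability $1-2^{-\Omega(n)}$, every end contains a solution.*

*Proof.* Multiplying the links of Lemma 4 by $U^a$ gives $U^a\simeq U^a\times(W+U)\simeq U^{a+1}$. Let $t=\lceil r/\beta\rceil$, a constant. An element of $U^t$ has at least $rn$ free base-$p$ digits. Grouping $rn$ of them $r$ at a time identifies $U^t$ with $Z\times\mathbb Z_d^n$, for a signed set $Z$. By Lemma 5,
$$\mathbf 1\simeq W+U\simeq U\simeq\dots\simeq U^t=Z\times\mathbb Z_d^n\simeq Z\times Q\simeq\emptyset .$$
Now apply Lemmas 2 and 3. □

# 4 Hardness of Constant Approximation

## 4.1 Basic Notations and the Main Results

A profile is *$\eta$-well-supported* if each pure strategy played with positive probability earns within $\eta$ of a best response. We use two known facts.

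**Lemma 6 (Well-Supported Equilibria [13]).** *If payoffs lie in $[0,1]$ and $0<\eta\le1$, an $\eta^2/8$-approximate equilibrium can be turned into an $\eta$-well-supported one in polynomial time.*

*Proof.* Each player puts mass at most $\eta/4$ on strategies that are more than $\eta/2$ worse than a best response. Delete these and renormalize. The payoff of each pure strategy moves by at most $\eta/4$. □

**Lemma 7 (Bivariate Testing [27]).** *Let $\gamma>0$ and $q\ge\nu>2\gamma\nu+2k$. For $i,j\in[\nu]$, let $r^{(i)}$ and $c^{(j)}$ be univariate polynomials over $\mathbb F$ of degree less than $k$. Suppose $r^{(i)}(j)\ne c^{(j)}(i)$ for less than a $\gamma^2$ fraction of the pairs $(i,j)$. Then some polynomial of degree less than $k$ in each of two variables agrees at $(i,j)$ with both $r^{(i)}(j)$ and $c^{(j)}(i)$, for all but a $2\gamma^2$ fraction of the pairs.*

This section proves the following.

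**Theorem 2 (Square-Root Reduction).** *There is an absolute constant $\epsilon>0$ with the following property. A LINE instance of size $s$ over $\mathbb F_q$ can be mapped, in deterministic time $q^{O(\sqrt s)}$, to a bimatrix game with $q^{O(\sqrt s)}$ strategies and payoffs in $[0,1]$. From any $\epsilon$-approximate Nash equilibrium, an end can be computed in time polynomial in the sizes of the game and the equilibrium.*

Theorems 1 and 2 together give our main result.

**Theorem 3 (Main).** *There is an absolute constant $\epsilon>0$ such that the following holds for every prime power $d\ge3$ and every $C>c_d$. A randomized algorithm maps any $\mathbf H\in\mathbb Z_d^{n\times\lceil Cn\rceil}$, in time $N^{O(1)}$, to an $N\times N$ bimatrix game with payoffs in $[0,1]$, where*
$$N=2^{O(\sqrt n\,\log^{3/2}n)}.$$
*With probability $1-2^{-\Omega(n)}$, every $\epsilon$-approximate Nash equilibrium of this game yields, in polynomial time, a nonzero binary vector $\mathbf e$ with $\mathbf H\mathbf e=\mathbf 0$.*

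## 4.2 Outline of the Reduction

By Lemma 1 we may start from a FLAT-LINE instance of width $k$. The game has two memory *slots*, meant to store vectors $\mathbf z_1,\mathbf z_2\in\mathbb F^{k\times k}$. They are examined by five *tests* and rewritten in five *modes*. Four of each are listed below.

| $t$ | test $T_t$ | slots of $T_t$ | mode $t$ reads | having read $\mathbf z$, it writes |
|---|---|---|---|---|
| 0 | $\mathbf z_2\in V$ | 2 | slot 2 | $(\mathbf z,\mathbf z)$ |
| 1 | $\mathbf z_1=\mathbf z_2\in V$ | 1, 2 | slot 1 | $(\mathbf z,\mathbf z)$ |
| 2 | $\mathbf z_1\in V$ | 1 | slot 1 | $(\mathbf z,\mathrm{succ}(\mathbf z))$ |
| 3 | $\mathbf z_1\to\mathbf z_2$ is an edge | 1, 2 | slot 2 | $(\mathrm{pred}(\mathbf z),\mathbf z)$ |

The fifth test, $T_*$, examines slot 2 and asks whether $\mathbf z_2=\mathbf 0$. The fifth mode, *reset*, reads nothing and writes $(\mathbf 0,\mathbf 0)$.

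The pairs that fail a test form a union of $q^{O(1)}$ *forbidden flats*. Each has at most five equations and involves only the slots of that test. For example, $\mathbf z_2\ne\mathrm{succ}(\mathbf z_1)$ means that $\mathbf z_1$ lies in some cell $\Phi$ and some coordinate of $\mathbf z_2-\mathbf z_1-\Delta_\Phi$ takes some nonzero value.

Each test produces a signal in $[0,1]$. A *clock*, which is a point of the unit disc, selects the mode. Unless the memory contains an end, the signals relevant to the clock's position must be integers. We steer the clock so that it cannot then be at rest.

## 4.3 The Clock

Let $D$ be the closed unit disc in $\mathbb C$, and let $E(t)=\exp(2\pi\sqrt{-1}\,t)$. Write a nonzero $\omega\in D$ as $|\omega|E(\theta/4)$ with $\theta\in[0,4)$.

For $\mathbf f=(f_0,f_1,f_2,f_3,f_*)\in[0,1]^5$, put $f_4=f_0-f_*$. For $\theta\in[0,4]$, let $\varphi(\theta,\mathbf f)=f_t$ when $\theta$ is within $1/3$ of the integer $t$, and interpolate linearly in between.

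**Definition 6 (Admissible Pairs).** *A pair $(\omega,\mathbf f)\in D\times[0,1]^5$ is admissible if:*

1. *$f_*=1$ whenever $|\omega|<1/4$;*
2. *$f_*\in\{0,1\}$ whenever $\omega\ne0$ and $\theta\notin[1/3,\,11/3]$;*
3. *$\varphi(\theta,\mathbf f)$ is an integer whenever $|\omega|>3/4$.*

**Lemma 8 (Steering).** *There is a continuous $F:D\times[0,1]^5\to D$ with $|F(\omega,\mathbf f)-\omega|=1/4$ for every admissible pair.*

*Proof.* Conditions 1 and 2 define a closed set $\mathcal K$. On it, put
$$v(\omega,\mathbf f)=-E\Big(\min(1,4|\omega|)\cdot\big(\theta/4+\varphi(\theta,\mathbf f)\big)\Big),\qquad v(0,\mathbf f)=-1 .$$
We claim that $v$ is continuous on $\mathcal K$. At $\omega=0$ this holds because $\theta/4+\varphi$ is bounded. The only other issue is the ray $\theta=0$. On its two sides, $\theta/4+\varphi$ tends to $f_0$ and to $1+f_0-f_*$. If $|\omega|<1/4$, these are equal by condition 1. Otherwise $\min(1,4|\omega|)=1$, and they differ by an integer by condition 2. This proves the claim.

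Condition 3 says that $v=-\omega/|\omega|$ whenever $|\omega|>3/4$. So the admissible pairs form a closed set, and $F=\omega+v/4$ maps this set into $D$. Extend $F$ by Tietze's theorem, and compose with the nearest-point projection onto $D$. □

The map $F$ does not depend on the instance. We also assign a region of $D$ to each mode:
$$\Omega_{\rm reset}=\{\omega:|\omega|\le0.6\},\qquad \Omega_t=\{\rho E(\theta/4):0.4\le\rho\le1,\ t-0.1\le\theta\le t+1.1\}.$$
The relative interiors of these five regions cover $D$.

## 4.4 Construction of the Game

Let $\nu=100k$ and $\delta=1/200$. Let $\eta\le\delta/10$ be a small positive rational absolute constant, fixed in Section 4.6, and let $M=6/\eta$.

For $\mathbf z\in\mathbb F^{k\times k}$, let $\hat{\mathbf z}(X,Y)$ be the polynomial of degree less than $k$ in each variable with $\hat{\mathbf z}(a,b)=z_{a,b}$ for $a,b\in[k]$. For $i,j\in[\nu]$, we call $\hat{\mathbf z}(i,Y)$ the $i$-th row of $\mathbf z$, and $\hat{\mathbf z}(X,j)$ its $j$-th column.

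**The second player.** A pure strategy has three components.

- A *column* $(j,c_1,c_2)$. Here $j\in[\nu]$, and each $c_\sigma$ is a polynomial of degree less than $k$ or the symbol $\bot$.
- A *dial* $(\omega,\mathbf g)$ from a fixed finite rational $\eta$-net of $D\times[0,1]^5$.
- A set $I\subseteq[\nu]$.

**Certificates.** Consider an equation $\langle\lambda_1,\mathbf z_1\rangle+\langle\lambda_2,\mathbf z_2\rangle=\alpha$, with $\lambda_1,\lambda_2\in\mathbb F^{k\times k}$. A certificate for it is a polynomial $\pi$ of degree at most $2k-2$ with $\sum_{b\in[k]}\pi(b)=\alpha$. The column $(j,c_1,c_2)$ *accepts* it if
$$\pi(j)=\sum_{\sigma=1,2}\ \sum_{a\in[k]}\hat\lambda_\sigma(a,j)\,c_\sigma(a),$$
where $\bot$ is read as the zero polynomial. A certificate for a flat has one polynomial for each equation, and is accepted if all of them are.

**The first player.** A pure strategy has the following components.

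- A *row*. It consists of an index $i\in[\nu]$, a mode $\mu$, and polynomials $r_1,r_2$ of degree less than $k$.
  - If $\mu$ is reset, then $r_1=r_2=0$.
  - Otherwise $\mu$ reads a slot $\sigma$ and fills the other slot using $\mathrm{succ}$, $\mathrm{pred}$ or the identity. The row also names a cell $\Phi$ of that map and a certificate for $\mathbf z_\sigma\in\Phi$. The polynomial $r_\sigma$ is arbitrary, and $r_{3-\sigma}=r_\sigma+\hat\Delta_\Phi(i,Y)$. The identity has a single cell, with no equations and $\Delta_\Phi=\mathbf 0$.
- For each test, a *verdict*. This is silence, or one of the slots of the test, or one of its forbidden flats together with a certificate.
- A *hand* $\omega'$ from a fixed finite rational $\eta$-net of $D$.
- A set $J\subseteq[\nu]$.

**Payoffs.** The row and the column *match on slot $\sigma$* if $c_\sigma\ne\bot$ and $r_\sigma(j)=c_\sigma(i)$. Let $\tilde F$ be $F$ rounded to the nearest hand. Only its finitely many values on dials are used, and they are constants of the reduction.

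Each player receives the sum of his or her terms in the following table.

| player | component | term |
|---|---|---|
| 1 | row | $3\cdot\mathbb 1[\omega\in\Omega_\mu]$ |
| 1 | row, if $\mu$ reads slot $\sigma$ | $\mathbb 1[\text{match on }\sigma]+\mathbb 1[\text{certificate accepted}]$ |
| 1 | each verdict | $0$ for silence; $\ \mathbb 1[c_\sigma=\bot]-\delta$ for slot $\sigma$; $\ \mathbb 1[\text{certificate accepted}]-\frac12$ for a flat |
| 1 | hand | $-\lvert\omega'-\tilde F(\omega,\mathbf g)\rvert^2$ |
| 1 | $J$ and $i$ | $\big(\mathbb 1[j\in J]-\lvert J\rvert/\nu\big)-M\big(\mathbb 1[i\in I]-\lvert I\rvert/\nu\big)$ |
| 2 | each $c_\sigma$ | $1-\delta$ if $c_\sigma=\bot$, and otherwise $\mathbb 1[\text{match on }\sigma]$ |
| 2 | dial | $-\lvert\omega-\omega'\rvert^2-\sum_T\big(g_T-\mathbb 1[\text{the verdict on }T\text{ is silence}]\big)^2$ |
| 2 | $I$ and $j$ | $\big(\mathbb 1[i\in I]-\lvert I\rvert/\nu\big)-M\big(\mathbb 1[j\in J]-\lvert J\rvert/\nu\big)$ |

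A pure strategy consists of $O(k)$ field elements, $O(1)$ flats, a subset of $[\nu]$, and $O(1)$ further bits. So there are $q^{O(k)}$ strategies, and the game can be written down in time $q^{O(k)}$. Its payoffs are bounded by an absolute constant.

## 4.5 Properties of the Gadgets

Fix an $\eta$-well-supported equilibrium of this game. A component is *played* if it occurs with positive probability. Since payoffs are sums, no played component can be improved by more than $\eta$ while the other components stay fixed.

The *signal* $f_T$ of a test $T$ is the probability that its verdict is silence. The signals of $T_0,\dots,T_3,T_*$ form the vector $\mathbf f$.

**Lemma 9 (Nearly Uniform Indices).** *The distributions of $i$ and $j$ are within total variation distance $2\eta$ of uniform. In particular, any set of at most $2k$ indices has probability at most $0.03$.*

*Proof.* Let $\xi$ be the distance for $i$. Every played $I$ has $\Pr[i\in I]-|I|/\nu\ge\xi-\eta$. So the first player pays an expected penalty of at least $M(\xi-\eta)$. Switching to a reset row with a uniform index makes the expected penalty zero, and loses at most $5$ in the row terms. Hence $M(\xi-\eta)\le5+\eta$, and $\xi\le2\eta$. The same argument applies to $j$, since the column terms total between $0$ and $2$. Finally, $2k/\nu+2\eta\le0.03$. □

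**Definition 7 (Holding).** *Slot $\sigma$ holds $\mathbf z$ if $c_\sigma$ is the $j$-th column of $\mathbf z$ with probability at least $0.9$. It holds $\mathbf z$ exactly if this probability is $1$.*

**Lemma 10 (Certificates).** *Suppose that each slot involved in a flat holds a vector. If these vectors lie in the flat, some certificate is accepted with probability at least $0.8$. Otherwise every certificate is accepted with probability at most $0.23$.*

*Proof.* With probability at least $0.8$, the column is correct on all the slots involved. A correct column accepts $\pi$ exactly when $\pi(j)=\pi^*(j)$, where
$$\pi^*(Y)=\sum_\sigma\sum_{a\in[k]}\hat\lambda_\sigma(a,Y)\,\hat{\mathbf z}_\sigma(a,Y).$$
This polynomial has degree at most $2k-2$, and $\sum_{b\in[k]}\pi^*(b)$ is the left-hand side of the equation. If all equations hold, the polynomials $\pi^*$ form the required certificate. If one fails, every certificate for it differs from $\pi^*$, and so agrees with $\pi^*$ on fewer than $2k$ indices. By Lemma 9, it is accepted with probability at most $0.2+0.03$. □

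**Lemma 11 (Tests).** *Let $T$ be a test.*

1. *If $f_T>0$, then each slot of $T$ holds a vector, and these vectors pass $T$.*
2. *If each slot of $T$ holds a vector exactly, then $f_T=1$ if these vectors pass $T$, and $f_T=0$ otherwise.*

*Proof.* For part 1, silence is played, so no verdict on $T$ earns more than $\eta$. Let $\sigma$ be a slot of $T$. Then $\Pr[c_\sigma=\bot]\le\delta+\eta$. A played column with $c_\sigma\ne\bot$ matches on $\sigma$ with probability at least $1-\delta-\eta$, since $\bot$ is an alternative. So a mismatch on $\sigma$ has probability at most $2\delta+2\eta$.

Make both indices uniform, keeping the conditional distributions given the index and choosing these arbitrarily for unplayed indices. A mismatch now has probability at most $2\delta+6\eta<0.015$. By averaging, we can fix one polynomial $r_\sigma$ for each $i$ and keep this bound against the random column. By averaging again, the bound also holds for some choice of one $c_\sigma$ for each $j$.

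Replace $\bot$ by zero in this choice, and apply Lemma 7 with $\gamma=1/8$. We get a vector $\mathbf z$ such that $\hat{\mathbf z}$ differs from the fixed rows on at most a $1/32$ fraction of the pairs $(i,j)$. Hence the random column has $c_\sigma=\bot$ or $c_\sigma(i)\ne\hat{\mathbf z}(i,j)$ with probability less than $0.047$. If $c_\sigma$ is not the $j$-th column of $\mathbf z$, this event occurs for at least a $0.99$ fraction of the indices $i$. So $c_\sigma$ is incorrect with probability less than $0.05$ for uniform $j$, and less than $0.05+2\eta\le0.1$ in the equilibrium. Thus slot $\sigma$ holds $\mathbf z$.

If the held vectors failed $T$, then by Lemma 10 some forbidden flat would earn at least $0.3$, and silence would not be played. This finishes part 1, and also proves the failing case of part 2.

If the slots exactly hold vectors that pass $T$, then naming a slot earns $-\delta$ and naming a flat earns at most $-0.27$. Both are below $-\eta$, so only silence is played. □

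**Lemma 12 (Self-Correction).** *Suppose every played mode is reset or reads a slot that holds a vector. Suppose also that all played modes, applied to these vectors, write the same vector $\mathbf z'$ into slot $\sigma'$. Then slot $\sigma'$ holds $\mathbf z'$ exactly.*

*Proof.* Take a played row whose mode reads a slot $\sigma$ holding $\mathbf z$. With $i$ and $\mu$ fixed, the polynomial $r_\sigma$ affects only the matching term of the first player. The cell and its certificate affect only her acceptance term.

The $i$-th row of $\mathbf z$ matches with probability at least $0.9$. Any other polynomial agrees with it at fewer than $k$ points, and so matches with probability at most $0.13$. Hence $r_\sigma$ is the $i$-th row of $\mathbf z$. By Lemma 10, the named cell contains $\mathbf z$.

Consequently, in every played row, including reset rows, $r_{\sigma'}$ is the $i$-th row of $\mathbf z'$. For any $j$, the second player then earns $1$ from the $j$-th column of $\mathbf z'$, earns $1-\delta$ from $\bot$, and earns at most $0.03$ from any other polynomial. Only the first choice is played. □

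**Lemma 13 (Integral Signals).** *Suppose no slot exactly holds an end. Let $t\in\{0,1,2,3\}$.*

1. *If every played mode is $t-1$ or $t$ modulo $4$, then $f_t\in\{0,1\}$.*
2. *If $t$ is the only played mode, then $f_t=f_{t+1}$, where $f_4=f_0-f_*$.*
3. *If every played mode is $3$, $0$ or reset, then $f_*\in\{0,1\}$.*
4. *If reset is the only played mode, then $f_*=1$.*

*Proof.* For part 1, suppose $f_t>0$. By Lemma 11, the slots of $T_t$ hold vectors that pass $T_t$. By the table in Section 4.2, each of the modes $t-1$ and $t$ reads one of these slots and writes the same vectors back into the slots of $T_t$. For $t=3$, this uses $\mathrm{succ}(\mathbf z_1)=\mathbf z_2$ and $\mathrm{pred}(\mathbf z_2)=\mathbf z_1$. By Lemma 12 the vectors are held exactly, so $f_t=1$.

For part 2, the tests concerned are $T_t$ and $T_{t+1}$ if $t\le2$, and $T_3,T_0,T_*$ if $t=3$. If all their signals vanish, there is nothing to prove. Each of these tests examines the slot read by mode $t$, so otherwise this slot holds some $\mathbf z$. By Lemma 12, the two slots exactly hold the pair written by mode $t$. By Lemma 11, each signal is then the truth value of its test. Moreover $\mathbf z$ is held exactly, so it is not an end.

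- For $t=0$ and $t=1$, both signals equal $\mathbb 1[\mathbf z\in V]$.
- For $t=2$, we have $f_2=\mathbb 1[\mathbf z\in V]$, and $f_3$ indicates whether $\mathbf z$ has an outgoing edge. These agree.
- For $t=3$, we have $f_4=\mathbb 1[\mathbf z\in V\setminus\{\mathbf 0\}]$, and $f_3$ indicates whether $\mathbf z$ has an incoming edge. These agree, because $\mathbf z$ is not an end and $\mathbf 0$ has no incoming edge.

For part 3, if $f_*>0$ then slot 2 holds $\mathbf 0$. All three modes then write $\mathbf 0$ into slot 2. So it holds $\mathbf 0$ exactly, and $f_*=1$. Part 4 follows directly from Lemmas 12 and 11. □

## 4.6 Correctness of the Reduction

Below, $o(1)$ denotes a quantity that tends to zero with $\eta$, uniformly over instances and equilibria.

**Lemma 14 (The Clock Is at Rest).** *The played values of $\omega$ are within $o(1)$ of each other, and each satisfies $|F(\omega,\mathbf f)-\omega|=o(1)$. Every played mode $\mu$ has a played value of $\omega$ in $\Omega_\mu$, provided $\eta$ is small enough.*

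*Proof.* Let $\bar\omega$ be the mean hand. Up to an additive constant, a dial earns minus its squared distance from $(\bar\omega,\mathbf f)$. So every played dial is within $\sqrt{\eta+\eta^2}$ of this point. In the same way, every played hand, and hence $\bar\omega$, is within $\sqrt{\eta+\eta^2}$ of the mean of $\tilde F(\omega,\mathbf g)$. The first statement follows from the uniform continuity of $F$.

For small $\eta$, Lebesgue's number lemma puts all played values of $\omega$ in a single region. A row in the mode of that region earns at least $3$ from the row terms. A row with the same index, in a mode whose region contains no played $\omega$, earns at most $2$. Such a row is not played. □

*Proof of Theorem 2.* Fix $\eta$ so that Lemma 14 applies with both $o(1)$ terms below $0.01$. We claim that some slot exactly holds an end. Suppose not, and fix a played value $\omega$.

By Lemma 14, reset can be played only if $|\omega|\le0.61$. Mode $t$ can be played only if $|\omega|\ge0.39$ and $\theta$ is within $0.2$ of $[t,t+1]$ modulo $4$. We check the three conditions of Definition 6.

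1. If $|\omega|<1/4$, only reset is played. So $f_*=1$ by Lemma 13.4.
2. If $\omega\ne0$ and $\theta\notin[1/3,11/3]$, every played mode is $3$, $0$ or reset. So $f_*\in\{0,1\}$ by Lemma 13.3.
3. If $|\omega|>3/4$, reset is not played. There are two cases.
   - Suppose $\theta$ is within $1/3$ of an integer $t\in\{0,\dots,4\}$. Only modes $t-1$ and $t$ modulo $4$ can be played. Then $\varphi=f_t$ is an integer by Lemma 13.1, together with Lemma 13.3 when $t=4$.
   - Otherwise the only played mode is $t=\lfloor\theta\rfloor$. Then $f_t=f_{t+1}\in\{0,1\}$ by Lemmas 13.1 and 13.2, and $\varphi$ equals this value.

Thus $(\omega,\mathbf f)$ is admissible, and $|F(\omega,\mathbf f)-\omega|=1/4$. This contradicts Lemma 14 and proves the claim.

To find the end, take $k$ played columns with distinct indices, which exist by Lemma 9. For each slot on which none of them is $\bot$, interpolate a vector and check whether it is an end. Lemma 1 converts it to an end of the LINE instance.

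Finally, duplicate strategies to make the game square, and rescale its payoffs to $[0,1]$. The rescaling changes $\eta$ to another absolute constant $\eta'$. By Lemma 6, we may take $\epsilon=\eta'^2/8$. □

# 5 Complexity Consequences

Let $\epsilon$ be the constant of Theorem 3. By duplicating strategies, we may assume that $\log N=\Theta(\sqrt n\log^{3/2}n)$. Equivalently,
$$n=\Theta\big(\log^2N/(\log\log N)^3\big).$$

## 5.1 The Worst Case

**Theorem 4 (No Approximation Scheme).** *Suppose $\epsilon$-approximate Nash equilibria of $N\times N$ games can be found in randomized time $T(N)$. Then SUBSET-SUM$^d$ can be solved on every input in randomized time*

1. *$2^{O(\sqrt n\log^{3/2}n)}$, if $T(N)=N^{O(1)}$;*
2. *$2^{n^{(1+b)/2+o(1)}}$, if $T(N)=N^{O(\log^bN)}$ for a constant $0\le b<1$;*
3. *$2^{o(n)}$, if $T(N)=N^{o(\log N/(\log\log N)^3)}$.*

*The same statements hold for quantum algorithms.*

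*Proof.* Theorem 3 solves the problem in time $(N\cdot T(N))^{O(1)}$. Substitute the value of $\log N$. □

In particular, the first conjecture of the Introduction is false if finding a subset with sum zero among $3n$ vectors in $\mathbb F_3^n$ requires randomized time $2^{n^{0.51}}$.

The conclusions of Theorem 4 also hold for the following short integer solution problem. Given a modulus $4b$ and an $n\times5n$ integer matrix $\mathbf H$, find a nonzero $\mathbf u$ with $\mathbf H\mathbf u\equiv\mathbf 0\pmod{4b}$ and $\|\mathbf u\|_\infty\le b$. Indeed, solve SUBSET-SUM$^4$ for $\mathbf H$ modulo $4$ and output $b\,\mathbf e$. This adds only time polynomial in the input length.

## 5.2 The Average Case

Let $\mathcal D_n$ be the distribution of games obtained by applying Theorem 3 to a uniform $\mathbf H\in\mathbb F_3^{n\times3n}$. It can be sampled in time $N^{O(1)}$.

In *full-weight ternary decoding*, the input is a uniform $\mathbf H'\in\mathbb F_3^{n\times(3n-1)}$ and an independent uniform syndrome $\mathbf t\in\mathbb F_3^n$. The task is to find a vector $\mathbf u$ with $\mathbf H'\mathbf u=\mathbf t$ and no zero entry.

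**Theorem 5 (Hardness on Average).** *Suppose an algorithm running in time $T(N)$ finds an $\epsilon$-approximate Nash equilibrium of a game drawn from $\mathcal D_n$ with probability $\gamma$. Let $\gamma'=\gamma-2^{-\Omega(n)}$. Then, in time $(N\cdot T(N))^{O(1)}$, one can solve a uniform instance of SUBSET-SUM$^3$ with probability at least $\gamma'$, and full-weight ternary decoding with probability at least $\gamma'/(3n)$.*

*Proof.* The first statement follows from Theorem 3. For the second, let $\mathbf o$ be the all-ones vector. Insert $\mathbf H'\mathbf o-\mathbf t$ among the columns of $\mathbf H'$ at a uniformly random position. The resulting matrix is uniform and independent of that position. So, with probability at least $\gamma'/(3n)$, we find a solution that uses the inserted column. Its remaining entries form a binary vector $\mathbf e$ with $\mathbf H'(\mathbf o+\mathbf e)=\mathbf t$. Output $\mathbf o+\mathbf e$. □

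# 6 Extensions and Conclusion

## 6.1 Remarks

Theorem 2 also applies to ordinary END-OF-LINE, and it does not charge for parity gates.

**Corollary 1.** *Consider END-OF-LINE instances on $\{0,1\}^n$ whose circuits have $O(n)$ binary AND gates and any number of XOR and NOT gates. They reduce deterministically to finding an $\epsilon$-approximate Nash equilibrium of a game with $2^{O(\sqrt n\log n)}$ strategies.*

*Proof.* Each input of an AND gate, and each output of a circuit, is a possibly negated parity of circuit inputs and earlier AND gates. Over a large enough prime field of size $O(n)$, it costs one sum and one table. Give every non-Boolean vector a loop, and apply Theorem 2 with $s=O(n)$. □

This gives a proof of Rubinstein's theorem [28] that uses no PCP.

## 6.2 Open Questions

Our constant $\epsilon$ is very small, and we have not tried to estimate it. A factor $(\log\log N)^3$ also remains between the exponents of Theorem 4 and of [23].

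Theorem 3 does not reach learning with errors or worst-case lattice problems. Their known reductions to short integer solutions need the modulus to exceed the Euclidean length of the solution, which here can be about $\sqrt m$. Lemma 3 needs $m$ to be about $dn\ln d$. Together these force $m$ above $n^2$, where the game is too large to be useful. We nevertheless propose the following.

**Conjecture 1 (Lattices and Approximate Equilibria).** *If bimatrix games have a PTAS, then the length of a shortest nonzero vector of an $n$-dimensional lattice can be approximated within a polynomial factor in randomized time $2^{o(n)}$.*

# A Proof of Lemma 1

We compute and erase one register at a time, as in Bennett's reversible simulation [8] and Rubinstein's local form of END-OF-LINE [28].

The memory consists of two blocks $\mathbf u,\mathbf v\in\mathbb F^\kappa$ and the non-input registers of $S$ and $P$. It has at most $2s$ registers. Consider four *schedules*. Each starts with an arbitrary value in one *free* block and zeros elsewhere.

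1. Starting from $\mathbf u$: run $S$ on $\mathbf u$, copy its output to $\mathbf v$, and run $P$ on $\mathbf v$.
2. Starting from $\mathbf v$: run $P$ on $\mathbf v$, copy its output to $\mathbf u$, and run $S$ on $\mathbf u$.
3. Starting from $\mathbf v$: copy $\mathbf v$ to $\mathbf u$.
4. Starting from $\mathbf u$: copy $\mathbf u$ to $\mathbf v$.

Each step fills one new register by an instruction. The first two schedules have the same length $L\le2s-\kappa$, and the last two have length $\kappa$. Let $V_{a,t}$ be the set of memory contents reachable by exactly $t$ steps of schedule $a$. Arrange the *stages* $(a,t)$ in the cyclic order
$$(1,0),\dots,(1,L),\ (2,L),\dots,(2,0),\ (3,0),\dots,(3,\kappa),\ (4,\kappa),\dots,(4,0).$$
There are at most $4s+4<q$ stages, so one more register can store the stage. Let $V$ consist of the vectors whose stage register names a stage $(a,t)$ and whose memory lies in $V_{a,t}$. Pad with registers that must be zero, to reach dimension $k^2$ with $k=\lceil\sqrt{2s+1}\,\rceil\le3\sqrt s$. Then $100k<q$.

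The maps $\mathrm{succ}$ and $\mathrm{pred}$ move to the next and the previous stage. A move from $(a,t)$ to $(a,t+1)$ executes step $t+1$. The reverse move sets the register of that step to zero. A move between different schedules leaves the memory unchanged. Both maps fix the vectors whose stage register is out of range.

*Ends.* Within a schedule, executing and erasing a step are inverse bijections between $V_{a,t}$ and $V_{a,t+1}$. At three of the four junctions, the two sets coincide:
$$V_{2,0}=V_{3,0},\qquad V_{3,\kappa}=V_{4,\kappa},\qquad V_{4,0}=V_{1,0}.$$
So edges can be missing only between stages $(1,L)$ and $(2,L)$. The content produced from $\mathbf u$ by schedule 1 lies in $V_{2,L}$ exactly when $P(S(\mathbf u))=\mathbf u$. The content produced from $\mathbf v$ by schedule 2 lies in $V_{1,L}$ exactly when $S(P(\mathbf v))=\mathbf v$.

Thus the elements of $V$ with no outgoing edge correspond bijectively to the vertices of LINE with no outgoing edge, and likewise for incoming edges. Translate the instance so that the element of stage $(2,L)$ produced from $\mathbf v=\mathbf u_0$ becomes $\mathbf 0$. Ends of the new instance then correspond to ends of the old one.

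*Flats.* The value of an instruction is determined by two linear equations. For a table they are $z_a=\alpha$ and $z_b=\alpha'$. For a sum they are $z_a=\alpha$ and $\ell_\alpha(\mathbf z)=\alpha'$. In either case the resulting $q^2$ flats partition the space. Add one equation for the stage, and one for the current value of the register being written. On each resulting flat the move is a translation. Erasing moves and junction moves need fewer equations.

Finally, a vector lies outside $V$ exactly when its stage register is out of range, or some register outside the free block differs from the value prescribed at its stage. That value is zero, or the value of the register's instruction on the current memory. Each way of violating such a condition is a flat with at most four equations. There are $q^{O(1)}$ flats in all, and they can be listed in time $q^{O(1)}$. □
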